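\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\poly}{poly}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}[1]{\textsf{#1}}

\title{Optimal Multi-Key Open Addressing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An open-addressed table keeps its $n$ records in an array and keeps nothing else. Bender, Kuszmaul, and Zhou showed that such a table can be completely full and still support updates, and searches by one key, in constant time. A secondary index of any kind would seem to need $n$ additional pointers.

We show that secondary indices need no additional space, and we determine how much they slow down searches. Every table below is dynamic and occupies exactly $n$ slots.
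\begin{itemize}
\item Records with $k$ keys can be searched by any key in $O(k)$ worst-case time and updated in $O(k^2)$ time with high probability, for all $k$ up to $\Theta(\log n/\log\log n)$. For fixed $k$, every operation takes constant time.
\item The search time is optimal. Even a static table with polynomially many free slots needs $\Omega(k)$ probes.
\item For a fixed number of integer keys from a polynomial-size universe, predecessor search on every key takes the optimal $O(\log\log n)$ time.
\item Any $K$ computable labels per record can be indexed at a cost of $(K\log n)^{O(1)}$ per operation. This gives implicit dynamic orthogonal range searching in polylogarithmic time in every fixed dimension.
\end{itemize}
\end{abstract}

\section{Introduction}

What does a data structure lose if it may store nothing except a permutation of its data? The question goes back to Munro and Suwanda \cite{MS80} and to Yao \cite{Yao81}. Such structures are called \emph{implicit}, or, in the hashing literature, \emph{non-obliviously open-addressed} with load factor $1$.

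For searching by a single key, the answer is now known to be ``nothing.'' Franceschini and Grossi \cite{FG06} gave a comparison-based implicit dictionary with $O(\log n)$-time operations. Fiat, Naor, Schmidt, and Siegel \cite{FNSS92} gave a static hash table with constant query time. Most recently, Bender, Kuszmaul, and Zhou \cite{BKZ25} introduced \emph{partner hashing}, which is dynamic, resizable, and takes constant time per operation.

Data that must be reached in several ways is harder, because an array has only one order. Munro \cite{Mun79} raised this \emph{multikey} problem in 1979. Early solutions, based on $k$-d trees, have polynomial query time \cite{Mun79,AMM84}. Later work brought search by any one key down to logarithmic time \cite{Mun87,FMN91}, and to constant time with hashing \cite{FNSS92}, but these tables are static. Counting bits suggests a real obstacle. The order of $n$ records holds $n\log n$ bits, and a \emph{single} array of pointers to the records already takes that many.

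\paragraph{Secondary indices without space.}
Our first result is that a completely full array can serve as a dynamic hash table for all of its keys at once.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for $k\le c\log n/\log\log n$, some open-addressed table for records with $k$ keys has the following guarantees.
\begin{itemize}
\item \textbf{Load factor 1:} it occupies exactly $n$ slots whenever it holds $n$ records.
\item \textbf{Queries:} it finds the record with a given value of any one key, or reports that there is none, in $O(k)$ worst-case time.
\item \textbf{Updates:} it performs insertions and deletions in $O(k^2)$ time with high probability in $n$.
\item \textbf{Hash functions:} it uses $O(1)$ external hash functions, each $O(1)$-wise independent.
\end{itemize}
\end{theorem}

The case $k=1$ is the main theorem of \cite{BKZ25}, on which we build. The factor $k$ in the query time is forced by the model.

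\begin{theorem}\label{thm:lower}
Let $2\le k\le n^{1/4}$. Consider any open-addressed table for $n$ records with $k$ keys from $[n]$. It may be static, use fully random hash functions, occupy $\poly(n)$ slots, and keep $s$ extra words of $O(\log n)$ bits. Then some query, on some input, makes $\Omega(kn/(n+s))$ probes in expectation.
\end{theorem}

With $s=0$, the two theorems show that the optimal query time is $\Theta(k)$ at \emph{every} load factor from $1$ down to $1/\poly(n)$. So open addressing does have an inherent cost. That cost depends on the number of ways in which the data is accessed, and not on how full the array is.

The method also applies to indices other than hash tables.

\begin{theorem}\label{thm:ordered}
Fix a constant $k$, and let the keys be integers below $U\le\poly(n)$. Some open-addressed table with load factor $1$ answers predecessor and successor queries on each of the $k$ keys in $O(\log\log n)$ worst-case time, with updates in $O(\log\log n)$ amortized expected time.
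\end{theorem}

For $U=n^{1+\Omega(1)}$, this query time is optimal even with linear extra space \cite{PT06,PT07}. For a single integer key it is already exponentially below the $O(\log n)$ bound of \cite{FG06}. The proof is a reduction that accepts any linear-space predecessor structure.

Our last result allows many more indices, and allows labels to be shared among records.

\begin{theorem}\label{thm:general}
Let $K\le n^{1/3}$. Let $f_1,\dots,f_K$ map records to labels of $O(\log n)$ bits, each in $\poly\log n$ time. Some open-addressed table with load factor $1$ can, given $j$ and $\ell$, count or list the records $x$ with $f_j(x)=\ell$. Its expected time is $(K\log n)^{O(1)}$ per update, per query, and per listed record. Its answers are correct with high probability in $n$.
\end{theorem}

Thus any structure that files each record in polylogarithmically many fixed buckets can be made implicit, with polylogarithmic slowdown. Range trees are one example.

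\begin{corollary}\label{cor:range}
Fix $d$, and let $U\le\poly(n)$. A dynamic set of $n$ points in $[U]^d$ can be stored in $n$ slots so as to support orthogonal range counting and reporting. The expected time is $\poly\log n$ per operation and per reported point, and the answers are correct with high probability.
\end{corollary}

The best implicit bound that we know of for this problem is the $O(n^{1-1/d})$ query time of the $k$-d tree.

The idea behind the upper bounds is that an index is the \emph{inverse} of a function that is already stored. Given the address of a record, we can read the record and compute its label. An index goes from the label back to the address. Time-space tradeoffs for function inversion perform this step with a small fraction of the usual $n$ pointers, and that fraction fits in the memory which partner hashing encodes in the order of the records. The work lies in keeping the inverter up to date while records change, move, and vary in number. For Theorem~\ref{thm:main}, we also have to turn the keys into a \emph{permutation} that each update changes by only $O(1)$ transpositions.

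We do not know whether the $O(k^2)$ update time is optimal for growing $k$. For $k\gg\log n/\log\log n$, our upper and lower bounds on queries agree only up to a polynomial.

\subsection{Other related work}

Inverting a permutation by placing back pointers along its cycles is due to Hellman \cite{Hel80}. Munro, Raman, Raman, and Rao \cite{MRRR12} used it for succinct permutations, and the static multikey tables of \cite{FMN91,FNSS92} likewise economize on pointers by following permutations. Lemma~\ref{lem:perm} is a dynamic form of this technique.

Fiat and Naor \cite{FN99} showed how to invert arbitrary functions. Section~\ref{sec:general} uses a dynamic form of Oechslin's rainbow tables \cite{Oec03}. Function inversion has been used to shrink \emph{static} indices for substring search \cite{CK19} and range searching \cite{ACDI24}; those structures keep explicit auxiliary memory. Theorem~\ref{thm:lower} adapts the encoding argument for permutation inversion \cite{Yao90,DTT10} to probes that reveal $k$ permutations at once.

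The classical \emph{oblivious} model, in which each key follows one fixed probe sequence, is studied in \cite{BKZ24,FKK26}. Deterministic tables over very large universes are studied in \cite{Yao81,He26}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Records and tables.}
A record has $k$ keys and possibly other data. For each $j$, the $j$-th keys of the stored records are distinct. (Theorem~\ref{thm:general} needs this only for the first key.) A record occupies one slot and can be moved but not altered. A \emph{probe} reads one slot.

As in \cite{BKZ25}, the state of a table between operations is its array. The table also knows $n$ and can evaluate its external hash functions in constant time. During an operation it may flip coins, and it may hold $O(1)$ records and $O(1)$ words in registers. A word has $\Theta(\log n)$ bits.

Each theorem applies as long as its hypotheses on $n$ hold. If $k$ is constant, the hypothesis of Theorem~\ref{thm:main} excludes only tables of constant size, which can be scanned.

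\paragraph{High-probability guarantees.}
The sequence of operations is fixed in advance. ``With high probability'' (w.h.p.) means with probability $1-O(n^{-C})$, for a constant $C$ of our choice. We follow the convention of \cite{BKZ25} that a table which detects a failure event of this probability resamples its hash functions and is rebuilt.

\paragraph{Partner hashing.}
We use the following properties of the table of \cite{BKZ25}, applied to the first key of each record.

\begin{theorem}[{\cite[Sections 4 and 5]{BKZ25}}]\label{thm:host}
There is a constant $\gamma>0$ and an open-addressed table with load factor $1$, using $O(1)$ hash functions that are $O(1)$-wise independent, with the following properties.
\begin{enumerate}
\item[(a)] The records have distinct \emph{addresses} $0,\dots,n-1$. The record at a given address can be fetched in $O(1)$ worst-case time.
\item[(b)] An insertion or deletion takes $O(1)$ time w.h.p. It changes the contents of $O(1)$ addresses, which it can list together with their former records.
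\item[(c)] The table simulates a \emph{memory} of $\gamma n\log n$ bits. A word of it can be read in $O(1)$ worst-case time and written in $O(1)$ time w.h.p. Updates preserve the memory, apart from moving its right end. Addresses do not depend on what is written to it.
\end{enumerate}
\end{theorem}

Theorem 5.1 of \cite{BKZ25} is phrased as a dictionary, so we indicate where its proof supplies these properties. Addresses are the \emph{logical addresses} of that paper. If $y$ is physically in slot $a$, then the record with address $a$ is physically in the slot given by the logical address of $y$. This gives (a). Each update, including its migration work, changes $O(1)$ logical addresses, which gives (b).

The memory in (c) is the unused part of the \emph{core RAM}. The table's own metadata takes an arbitrarily small constant fraction of that RAM, and the rest can be migrated along with it. Writes change only the physical layout. Their analysis requires the written values to be independent of the random masks used in the encoding, and ours will be.

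\paragraph{Dynamic perfect hashing.}
The next structure assigns codes to strings without storing the strings.

\begin{theorem}[\cite{DMPP06}]\label{thm:ph}
Let $1\le e\le N$. One can maintain a set of at most $N$ strings of $O(\log N)$ bits, and give them distinct \emph{codes} in $[N+e]$, using $O(N\log\log N+N\log(N/e))$ bits. The code of a string stays fixed while the string is present, and can be computed in $O(1)$ worst-case time. Updates take $O(1)$ time w.h.p.
\end{theorem}

For an absent string, the computed code is arbitrary. Taking $e=N$ and indexing an array by codes, we can attach an $r$-bit value to each string in $O(N\log\log N+Nr)$ bits.

\paragraph{Other conventions.}
We write $[a]=\{0,\dots,a-1\}$. Logarithms are base $2$.

\section{A Warmup: Finding a Cell from Its Label}\label{sec:warmup}

In this section we work in ordinary memory. There are $N$ \emph{cells}, and each cell $a$ has a label $\lambda(a)$ of $O(\log N)$ bits. We do not store the labels. Instead, an oracle returns $\lambda(a)$ in time $\tau\ge1$.

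\begin{lemma}\label{lem:label}
Suppose that the labels are always distinct, and let $1\le t\le\log N$. There is a data structure of $O(\frac{N}{t}\log N+N\log\log N)$ bits that can be built in $O(N\tau)$ time w.h.p. and supports:
\begin{itemize}
\item $\op{Find}(\ell)$, which returns the cell with label $\ell$, if there is one, in $O(t\tau)$ worst-case time;
\item $\op{Relabel}(a)$, which is given the old and new labels of cell $a$, in $O(t\tau)$ time w.h.p.
\end{itemize}
\end{lemma}

\subsection{Inverting a changing permutation}

\begin{lemma}\label{lem:perm}
Let $\varphi$ be a permutation of $[R]$ that can be evaluated in time $\tau$, and let $1\le t\le\log R$. Using $O(R+\frac Rt\log R)$ bits, we can evaluate $\varphi^{-1}$ in $O(t\tau)$ worst-case time. We can update the structure in $O(t\tau)$ time w.h.p. when two values $\varphi(a)$ and $\varphi(b)$ are exchanged. It can be built in $O(R\tau)$ time w.h.p.
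\end{lemma}

\begin{proof}
View $\varphi$ as a union of directed cycles, and \emph{mark} some of the nodes. An \emph{arc} is the path from a mark to the next mark on its cycle, which may be the same mark. Each mark $u$ stores the previous mark, $\mathrm{prev}(u)$. The \emph{weight} of $u$ is the number of edges in the union of the arc ending at $u$ and the arc starting at $u$. We maintain two invariants:
\begin{enumerate}
\item[(I1)] Every arc, and every cycle without a mark, has at most $t$ edges.
\item[(I2)] Every mark has weight greater than $t$.
\end{enumerate}
Each edge counts toward at most two weights, so there are fewer than $2R/t$ marks. We keep the marks in a bitmap and attach their pointers using Theorem~\ref{thm:ph}. This gives the space bound.

\emph{Construction.} Traverse the cycles with the help of a bitmap of visited nodes. On each cycle longer than $t$, mark every $t$-th node. Such a cycle has at least two arcs, and all but at most one have length $t$. Both invariants follow.

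\emph{Inversion.} To find $\varphi^{-1}(v)$, walk forward from $v$. If we return to $v$ without meeting a mark, we have seen its predecessor. Otherwise let $u$ be the first mark at or after $v$. Then $v$ lies on the arc from $\mathrm{prev}(u)$ to $u$, so a walk from $\mathrm{prev}(u)$ finds its predecessor. By (I1), this takes $O(t)$ steps.

\emph{Exchange.} By walking, we can find the neighboring marks of a node, compute a weight, or add or remove a mark, each in $O(t)$ steps. Let $a'=\varphi(a)$ and $b'=\varphi(b)$ be the old values. First mark $a,a',b,b'$, which preserves (I1). The edges $a\to a'$ and $b\to b'$ are now arcs by themselves. Exchange the two values, and set $\mathrm{prev}(a')=b$ and $\mathrm{prev}(b')=a$. No other arc changes, so all pointers are correct and (I1) holds.

Only these four marks and their neighboring marks can violate (I2), since every other mark has the same two arcs as before. Examine these at most $12$ marks in turn, and remove each one whose current weight is at most $t$. A removal creates an arc or an unmarked cycle of length at most $t$, so it preserves (I1). It does not decrease the weight of any other mark. Hence one pass restores (I2).
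\end{proof}

\subsection{From permutations to labels}

\begin{proof}[Proof of Lemma~\ref{lem:label}]
Let $R=N+\lceil N/t\rceil$. Use Theorem~\ref{thm:ph} to give the $N$ labels codes in $[R]$. Since $t\le\log N$, this takes $O(N\log\log N)$ bits. Define
\[
\varphi(a)=\mathrm{code}(\lambda(a))\qquad\text{for } a<N.
\]
Exactly $R-N$ codes are unused. Assign them bijectively to the nodes $N,\dots,R-1$, and store these values of $\varphi$ explicitly, in $O(\frac Nt\log N)$ bits. Now $\varphi$ is a permutation of $[R]$ that can be evaluated in $O(\tau)$ time, and we apply Lemma~\ref{lem:perm} to it. During construction, a bitmap identifies the unused codes.

For $\op{Find}(\ell)$, compute $a=\varphi^{-1}(\mathrm{code}(\ell))$. Return $a$ if $a<N$ and $\lambda(a)=\ell$. Otherwise no cell has label $\ell$.

For $\op{Relabel}(a)$, save the old code $v=\varphi(a)$ in a register. Delete the old label from the perfect hash structure and insert the new one, which receives some code $v'$. All other codes are unchanged, so the register lets us keep evaluating the old $\varphi$. If $v'=v$, we are done. Otherwise $v'$ was unused, so $b=\varphi^{-1}(v')$ is at least $N$. Exchange $\varphi(a)$ and $\varphi(b)$ using Lemma~\ref{lem:perm}, and record $v$ as the explicit value of $b$.
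\end{proof}

This structure needs all $N$ cells to have labels. We will give each cell $a$ that is not in use a private \emph{dummy label}, which is computed from $a$ and differs from every real label. Adding or removing a record then becomes a relabeling.

\section{Full Tables with Many Indices}\label{sec:upper}

\subsection{Storing an index in the order of the records}

An \emph{index of capacity $N$} is a word-RAM data structure that tracks a set of \emph{active} addresses in $[N]$. It starts with none, after an initialization that does not look at any record. It supports $\op{Activate}(a)$, $\op{Deactivate}(a)$, and read-only queries about the records at active addresses. It may fetch those records at unit cost, and a record never changes while its address is active. It uses $O(1)$ registers in addition to its own memory.

\begin{lemma}\label{lem:host}
Suppose that, for each $N=\Theta(n)$, there is an index of at most $\frac{\gamma}{20}N\log N$ bits with initialization time $I$, query time $q$, and activation and deactivation time $u$. Then there is an open-addressed table with load factor $1$, query time $O(q)$, and update time $O(1+u+I/N)$.

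Worst-case query bounds carry over, as do high-probability, expected, and amortized bounds. The calls made to an index, and the records that it sees, are independent of its random bits.
\end{lemma}

\begin{proof}
Store the records in the table of Theorem~\ref{thm:host}. Divide the updates into \emph{epochs}, where an epoch that starts with $n_0$ records lasts for $n_0/8$ updates. During this epoch we build a new index of capacity $N=2n_0$. That index answers queries during the next epoch and is then discarded. Throughout its life, $\frac34n_0\le n\le\frac43n_0$. The very first index is built in one step.

In the first half of an epoch, each update performs $O(1+I/N)$ steps of the initialization. In the second half, each update advances a cursor by $O(1)$ positions, so that the cursor travels from $0$ to $N$. Between updates, the active addresses of an index are those below both its cursor and $n$.

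An update first runs on the underlying table. It changes $O(1)$ addresses, whose former records we keep in registers. In each of the two live indices, we deactivate the changed addresses that were active. While doing so, we answer fetches of changed addresses from the registers, so the index still sees the old records. We then activate every address that should be active and is not. This makes $O(1)$ calls per update.

It remains to lay out the memory. A header of $O(\log n)$ bits holds the epoch counters, the capacities, the cursor, and the registers of the suspended initialization. Let $\sigma=\frac{\gamma}{20}N\log N$. An index built in an even epoch uses bits $[\sigma,2\sigma)$, and one built in an odd epoch uses bits $[5\sigma,6\sigma)$. Consecutive values of $\sigma$ differ by a factor of less than $2$, so the two live indices are disjoint. Also $N\le\frac83n$, so $6\sigma\le\gamma n\log n$ for large $n$.

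By Theorem~\ref{thm:host}, each step of an index is simulated in constant time, in the worst case for reads and w.h.p. for writes. The independence claim holds because addresses do not depend on the memory.
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct an index of capacity $N$. Truncate an external pairwise independent hash function to $O(\log N)$ bits, and call its value on a key the \emph{fingerprint} of that key.

Keep a bitmap of the active addresses, and $k$ copies of the structure of Lemma~\ref{lem:label}, with $t=Ck$ for a large constant $C$. In copy $j$, the label of an active address is the fingerprint of the $j$-th key of its record. An inactive address has its dummy label. Thus $\tau=O(1)$. The total number of bits is
\[
k\cdot O\!\left(\frac{N\log N}{Ck}+N\log\log N\right)
= O\!\left(\frac1C+c\right)N\log N,
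\]
where the hidden constant depends on neither $C$ nor $c$. This is at most $\frac{\gamma}{20}N\log N$ when $C$ is large and $c$ is small.

To search for a value $x$ of key $j$, call $\op{Find}$ on the fingerprint of $x$ in copy $j$, and compare $x$ with the key of the record found. This takes $O(k)$ worst-case time.

An activation or deactivation makes one call to $\op{Relabel}$ in each copy, for a total of $O(k^2)$ time w.h.p. Before introducing a real label, we call $\op{Find}$ to check that it is not in use. If it is, two fingerprints have collided. This has probability $1/\poly(n)$, and we treat it as a failure. Initialization involves only dummy labels and takes $O(kN)$ time.

Lemma~\ref{lem:host} now gives the theorem. To delete a record by one of its keys, we first search for it.
\end{proof}

\subsection{Ordered queries}

In Lemma~\ref{lem:label}, a label may depend on the contents of the index as well as on the record. This lets us store an ordinary data structure on a small sample of the keys, and use inversion to reach the others.

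\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
Take any data structure that stores $m$ integers in $O(m)$ words, answers predecessor and successor queries in worst-case time $T$, and performs updates in amortized expected time $T$. The $y$-fast trie \cite{Wil83} with dynamic perfect hashing \cite{DKM94} has $T=O(\log\log U)$. We achieve time $O(T)$. We describe the index for one key; the full index consists of $k$ copies.

Let $g$ and $t$ be large constants. Partition $[U]$ into intervals that each contain between $g$ and $3g$ active keys, waiving the lower bound when there is only one interval. Store the left endpoints in the predecessor structure. Give the keys of each interval distinct \emph{tags} in $[3g]$, attached by Theorem~\ref{thm:ph}. The label of an active address whose record has key $x$ is
\[
\bigl(\text{left endpoint of the interval containing }x,\ \ \text{tag of }x\bigr).
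\]
A bitmap records which addresses currently have their dummy labels instead. The labels are distinct and can be computed in time $\tau=O(T)$, so Lemma~\ref{lem:label} applies. The space is
\[
O\bigl((1/g+1/t)N\log N+N\log\log N\bigr)
\]
bits. For large $g$ and $t$, all $k$ copies fit within the bound of Lemma~\ref{lem:host}.

We can fetch all records of an interval in $O(T)$ time, by calling $\op{Find}$ with each of the $3g$ tags. The predecessor or successor of a query lies in the interval of the query or in an adjacent one. So queries take $O(T)$ time.

To activate or deactivate an address, take the interval containing its key, together with one adjacent interval if there is one. Fetch their $O(g)$ records, and relabel those addresses with dummies. After adding or removing the key, these intervals contain at most $6g+1$ keys. They contain at least $2g-1$ keys unless there was only one interval. We can therefore re-cut their union into at most three legal intervals.

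Update the endpoints and the tags. This changes no other label, since all other intervals are untouched. Finally, give the affected active addresses their new labels. In total we make $O(1)$ calls to each underlying structure. Initialization takes $O(N)$ time, and Lemma~\ref{lem:host} completes the proof.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

The order of the records is worth only $O(n\log n)$ bits of advice, and this advice must help to invert $k-1$ independent permutations. A probe reveals all $k$ keys of a record, so we hide entire records from the decoder. We then recover their keys one at a time.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\pi_2,\dots,\pi_k$ be independent uniformly random permutations of $[n]$. Record $i$ is $(i,\pi_2(i),\dots,\pi_k(i))$. For $j\ge2$, let $t_{j,i}$ be the number of probes made by the query for value $\pi_j(i)$ of key $j$. At the cost of one additional probe, we may assume that this query probes record $i$. The extra words may be read for free.

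Let $t\ge1$ be the mean of $\E[t_{j,i}]$ over all $j$ and $i$. If $t>n^{1/4}$ we are done, so assume otherwise.

Put each $i\in[n]$ into a set $H$ independently with probability $\rho=1/(4t)$, and let $r=|H|$. The encoder and decoder share $H$ and all random bits of the table. Call $(j,i)$ \emph{bad} if $i\in H$ and the corresponding query probes some other record of $H$. Since $H$ is independent of the table, the expected number of bad pairs is at most
\[
\sum_{j,i}\rho^2\,\E[t_{j,i}]=\rho^2t(k-1)n=\rho(k-1)n/4 .
\]

Encode the permutations as follows.
\begin{enumerate}
\item Write the slot of each record $i$, and the extra words. This takes $S=O((n+s)\log n)$ bits.
\item For each $j$, write the restriction of $\pi_j$ to $[n]\setminus H$, using $\lceil\log(n!/r!)\rceil$ bits. This determines the set $\pi_j(H)$.
\item For each $j$ and each $v\in\pi_j(H)$, write one bit saying whether $(j,\pi_j^{-1}(v))$ is bad. If it is, write $\pi_j^{-1}(v)$ in $\lceil\log n\rceil$ bits.
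\end{enumerate}
The decoder knows which slots are empty, which record number is in each other slot, and all keys of the records outside $H$. For a value $v\in\pi_j(H)$ whose pair is not bad, it simulates the query until the query first probes a record of $H$. That record is $\pi_j^{-1}(v)$. So the decoder recovers all of the permutations.

The code is prefix-free given the shared randomness, so its expected length is at least $(k-1)\log n!$. Rearranging,
\[
S\ \ge\ (k-1)\Bigl(\E[\log r!]-1-\rho n-\tfrac14\rho n\lceil\log n\rceil\Bigr).
\]
We have $\log r!\ge r\log(r/e)$, and the right side is convex in $r$. Since $\rho\ge n^{-1/4}/4$,
\[
\E[\log r!]\ \ge\ \rho n\log(\rho n/e)\ \ge\ \rho n\bigl(\tfrac34\log n-4\bigr).
\]
For large $n$ it follows that $S\ge\frac13(k-1)\rho n\log n$. Therefore
\[
t=\frac1{4\rho}\ \ge\ \frac{(k-1)\,n\log n}{12\,S}=\Omega\!\left(\frac{kn}{n+s}\right).
\]
Removing the additional probe changes $t$ by at most a factor of $2$, because a query that returns a record must make at least one probe.
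\end{proof}

\section{Any Number of Labels}\label{sec:general}

Lemma~\ref{lem:label} spends $\Theta(\log\log N)$ bits per cell to make the codes distinct, which limits the number of indices. To prove Theorem~\ref{thm:general}, we need an inverter that uses much less than one bit per cell and tolerates repeated labels.

\subsection{Labels of bounded multiplicity}

\begin{lemma}\label{lem:rainbow}
Let $M,g,L$ be powers of two with $gL\le M$. Suppose that $M$ cells have labels of $O(\log M)$ bits, available from an oracle in time $\tau$, and that no label is ever used by more than $g$ cells. There is a data structure of $O((M/L+gL)\log M)$ words that can be built in $O(\tau M\log M)$ time and supports:
\begin{itemize}
\item listing the cells with a given label, correctly w.h.p.;
\item changing the label of one cell.
\end{itemize}
Both operations take $\tau\cdot(gL\log M)^{O(1)}$ expected time, provided that the operations are independent of the structure's random bits.
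\end{lemma}

The structure consists of $\Theta(g\log M)$ independent \emph{copies} of the following. Let $Z=M/(gL)$. Choose mutually independent hash functions $h_1,\dots,h_{L+1}$ from pairwise independent families, and store their seeds. The first $L$ have range $[M]$, and the last has range $[Z]$. For each $z\in[Z]$, \emph{chain $z$} visits the cells
\[
a_1=h_1(z),\qquad a_{p+1}=h_{p+1}(\lambda(a_p))\quad(1\le p<L),
\]
and ends in \emph{bucket} $h_{L+1}(\lambda(a_L))$. Each bucket stores a doubly linked list of the chains that end in it. One copy takes $O(Z+L)$ words and can be built in $O(ZL\tau)$ time. This gives the stated space and construction bounds.

Let $\beta(\ell,p)$ be the bucket reached by a walk that has label $\ell$ at step $p$ and then continues by the same rule. Every chain that visits a cell with label $\ell$ at step $p$ is in the list of $\beta(\ell,p)$.

\begin{claim}\label{claim:merge}
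Fix the labels. In one copy, two distinct chains have equal labels at some common step with probability at most $1/Z$. For any $\ell$ and $p$, the expected number of chains in $\beta(\ell,p)$ is at most $2$.
\end{claim}

\begin{proof}
Suppose that two walks have different labels at one step. Conditioned on the hash functions used so far, their next cells are independent and uniform. Those cells have equal labels with probability at most $g/M$. The same holds for the first cells of two distinct chains. A union bound over $L$ steps gives $gL/M=1/Z$.

Now compare a chain with the walk from $(\ell,p)$. The chain's cell at step $p$ is uniform, so it has label $\ell$ with probability at most $g/M$. By the same union bound, the two have equal labels at some step with probability at most $1/Z$. If they never do, they end in the same bucket with probability $1/Z$. Sum over the $Z$ chains.
\end{proof}

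\begin{claim}\label{claim:cover}
Fix the labels and a cell $a$. In one copy, some chain visits $a$ with probability at least $1/(3g)$.
\end{claim}

\begin{proof}
Let $X$ count the pairs $(z,p)$ such that chain $z$ visits $a$ at step $p$. Then $\mu=\E[X]=ZL/M=1/g$.

Two visits at different steps both occur with probability $1/M^2$, since the later cell is uniform given the earlier hash functions. Consider two visits by different chains at the same step. By Claim~\ref{claim:merge}, the chains had equal labels at the previous step with probability at most $1/Z$. So both visits occur with probability at most $1/M^2+1/(ZM)$. Hence
\[
\E[X^2]\ \le\ \mu+\mu^2+\frac{LZ^2}{ZM}\ \le\ 3\mu,
\]
and $\Pr[X\ge1]\ge\mu^2/\E[X^2]\ge\mu/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rainbow}]
By Claim~\ref{claim:cover}, w.h.p. every cell is visited in some copy. To look for label $\ell$, walk along every chain in the buckets $\beta(\ell,1),\dots,\beta(\ell,L)$ of every copy. This meets every visited cell with label $\ell$. By Claim~\ref{claim:merge}, it takes $O(L^2\tau)$ expected time per copy. To list the cells without repetition in $O(1)$ registers, we repeat the scan at most $g+1$ times, each time taking the smallest cell above the previous one.

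Suppose that cell $a$ changes its label from $\ell$ to $\ell'$. We can evaluate both labelings, as they differ only at $a$. A chain that did not visit $a$ is unaffected. A chain that did is in one of the buckets $\beta(\ell,p)$, computed under the old labeling. We go through these buckets, recompute the end of each chain under the new labeling, and move the chain if necessary.

Only chains that began in these $L$ buckets are examined, and there are at most $2L$ of them in expectation. Each is examined at most $L$ times. So the expected time is $O(L^3\tau)$ per copy. Afterwards every chain is in the bucket that the new labeling prescribes, so the two claims apply again.
\end{proof}

\subsection{Labels of arbitrary multiplicity}

Now let each active cell have a \emph{value}, which any number of cells may share. We split each value according to the bits of the cell numbers.

For a value $v$ and a binary string $w$, the \emph{node} $(v,w)$ contains the active cells of value $v$ whose $(\log M)$-bit number begins with $w$. A node is \emph{heavy} if it contains more than $g$ cells, and \emph{light} otherwise. The \emph{path} of an active cell consists of the nodes that contain it, in order of increasing length of $w$. The last of these is light.

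Store the heavy nodes and their sizes in a balanced search tree. Each length of $w$ has fewer than $M/g$ heavy nodes, so the tree takes $O((M/g)\log M)$ words. Define the label of an active cell to be the first light node on its path, and give inactive cells their dummy labels. Each label is used at most $g$ times. It can be computed from the value in $O(\log^2M)$ time. We store these labels with Lemma~\ref{lem:rainbow}.

\paragraph{Queries.}
Suppose that a node is a root, or has a heavy parent. To list its cells, traverse the heavy nodes in its subtree, and apply Lemma~\ref{lem:rainbow} to each first light node reached. If there are $m$ cells, this visits $O(1+m\log M)$ nodes. To list the cells of value $v$, start at the root $(v,\text{empty string})$. To count them, read the size of the root if it is heavy, and otherwise list its at most $g$ cells.

\paragraph{Updates.}
Suppose that cell $a$ is activated or deactivated. Only nodes on its path change size. Let $\nu$ be the first node on this path that is light before or after the change. The nodes above $\nu$ are heavy both before and after, so no cell outside $\nu$ changes its label. Also, $\nu$ contains at most $g+1$ cells, and it is a root or has a heavy parent. We proceed in three steps.
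\begin{enumerate}
\item List the cells of $\nu$ into a work area of $O(g)$ words, and relabel them with dummies one at a time. The label oracle consults the work area to see which cells have been processed.
\item Add or remove $a$ in the work area, and update the search tree along the path of $a$. Sizes above $\nu$ change by one. The other sizes are counted from the work area.
\item Give the cells in the work area their new labels, one at a time.
\end{enumerate}
No label is ever used more than $g$ times, and there are $O(g)$ relabelings.

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We construct an index of capacity $N$. Let $M$ be $KN$ rounded up to a power of two, with one cell for each pair $(a,j)$ of an address and a function. If address $a$ is active and holds $x$, then this cell is active and has value $(j,f_j(x))$. Activating or deactivating an address updates its $K$ cells in turn. A bitmap of $N$ bits and $O(1)$ registers determine which cells are active.

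Let $g=L$ be $CK\log N$ rounded up to a power of two, for a large constant $C$. The structures of the previous two subsections take
\[
O\bigl((M/L+M/g+gL)\log M\bigr)=O(N/C)+o(N)
\]
words, where we used $K\le n^{1/3}$. For large $C$, this meets the bound of Lemma~\ref{lem:host}. The oracle time is $\poly\log n$. Initialization uses only dummy labels and takes $KN\poly\log n$ time. Every operation makes $(K\log n)^{O(1)}$ calls to Lemma~\ref{lem:rainbow}, plus $O(\log n)$ calls per listed record.

It remains to check the independence hypothesis of Lemma~\ref{lem:rainbow}, because updates use the results of its queries. Consider an ideal run in which every listing is correct. Its sequence of labelings is determined by the calls made to the index. By Lemma~\ref{lem:host}, those calls are independent of the index's random bits. So the expected time bounds hold in the ideal run.

An index passes through only $\poly(n)$ labelings before it is discarded. By Claim~\ref{claim:cover} and a union bound, w.h.p. every cell is visited under every one of them. In that case the real run equals the ideal run. An ideal operation never takes more than some fixed polynomial time, and we declare a failure if a real operation exceeds this time or its memory bound. Choosing the error probability to be a small enough inverse polynomial, non-ideal runs add $o(1)$ to the expected time. Lemma~\ref{lem:host} completes the proof.
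\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Round $U$ up to a power of two, and use each point as its own first key. A \emph{dyadic box} is a product of $d$ dyadic intervals. There are $K=(\log U+1)^d$ shapes of dyadic box, and a point lies in exactly one box of each shape. Let $f_j(x)$ be the box of shape $j$ that contains $x$. Any query box is a disjoint union of at most $(2\log U)^d$ dyadic boxes. Count or list the points in each of them using Theorem~\ref{thm:general}.
\end{proof}

\end{document}
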